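\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\ceil}[1]{\lceil #1 \rceil}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\base}{\operatorname{base}}

\begin{document}

\title{Streaming Edge Coloring: The Tradeoff Between Palette Size and Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study one-pass edge coloring of an $n$-vertex graph of maximum degree $\Delta$ whose edges arrive in an arbitrary order. With $\tilde O(n)$ space, Chechik, Mukhtar and Zhang obtained $\tilde O(\Delta^{1.5})$ colors, and Chechik, Chen and Zhang obtained $\Delta^{4/3+\epsilon}$ colors for simple graphs. The known algorithms with $O(\Delta)$ colors use $\tilde O(n\sqrt\Delta)$ space.

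We determine the whole tradeoff between a linear palette and linear space, up to constant factors in the exponent. For $C$ between a large constant and $2^{c\sqrt{\log\Delta}}$, the number of bits per vertex that is necessary and sufficient for $C\Delta$ colors, uniformly in $n$, is
\[
2^{\Theta\left(\sqrt{\log\Delta\,\cdot\,\log(2+\log\Delta/\log^2C)}\right)} .
\]
The two ends of this curve are not symmetric. With $O(n)$ bits the best palette has size $\Delta\cdot2^{\Theta(\sqrt{\log\Delta})}$, while $O(\Delta)$ colors take $2^{\Theta(\sqrt{\log\Delta\log\log\Delta})}$ bits per vertex. The algorithm is online, works for multigraphs and for all $n$, and continues below linear space: $\Delta^{1.5}$ colors take only $n/\Delta^{1/2-o(1)}$ bits when $n\ge\sqrt\Delta$. The lower bound holds for randomized W-streaming algorithms on simple bipartite graphs, once $n$ is large in terms of $\Delta$.
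\end{abstract}

\section{Introduction}

An edge coloring is as large as the graph it colors, so an algorithm with small memory has to release it in pieces. The W-streaming model \cite{DFR06} allows this by giving the algorithm a write-only output stream. The difficulty is that the algorithm must avoid the colors it has already written, although it cannot remember them.

Behnezhad et al.\ \cite{BDHKS19} initiated the study of this problem. For adversarial orders they used $O(\Delta^2)$ colors and $\tilde O(n)$ space, and they asked whether $O(\Delta)$ colors are possible in near-linear space. Charikar and Liu \cite{CL21} and Ansari et al.\ \cite{ASZ22} obtained $O(\Delta^2/s)$ colors in $\tilde O(ns)$ space. Chechik, Mukhtar and Zhang \cite{CMZ24} colored multigraphs with $\tilde O(\Delta^{1.5})$ colors in $\tilde O(n)$ space. Independently, Saneian and Behnezhad \cite{SB24} obtained $O(\Delta^{1.5}/s+\Delta)$ colors in $\tilde O(ns)$ space, and Ghosh and Stoeckl \cite{GS24} obtained $O(\Delta)$ colors online in $\tilde O(n\sqrt\Delta)$ space. The best published bound in $\tilde O(n)$ space is $\Delta^{4/3+\epsilon}$ colors for simple graphs, due to Chechik, Chen and Zhang \cite{CCZ25}.

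In each of these results, the palette exceeds $\Delta$ or the space exceeds $n$ by a power of $\Delta$. We ask how much memory per vertex a palette of size $C\Delta$ really takes.

\subsection{Our result}

We write $\log$ for the binary logarithm and measure space in bits. The degree bound $\Delta$ is known in advance, and a palette of size $K$ is the set $\{1,\dots,\floor K\}$. An algorithm is \emph{online} if it colors each edge before reading the next one. Put
\[
\sigma(\Delta,C)=\sqrt{\log\Delta\cdot\log\Big(2+\frac{\log\Delta}{\log^2C}\Big)} .
\]

\begin{theorem}\label{upper}
There is a constant $C_0$ such that for all $n$ and $C_0\le C\le\Delta$, a randomized online algorithm colors every $n$-vertex multigraph of maximum degree at most $\Delta$ from a palette of size $C\Delta$, in expected space
\[
\ceil{n/C}\cdot 2^{O(\sigma(\Delta,C))}.
\]
The coloring is always proper, and the space includes all stored random bits. With an extra factor $O(\log(n\Delta))$, the space bound holds with high probability.
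\end{theorem}

This improves the theorem of \cite{CMZ24} in either resource. In $\tilde O(n)$ space it gives $\Delta\cdot2^{O(\sqrt{\log\Delta})}$ colors.\footnote{If $n\le C$, give every edge its own color.} With $\Delta^{1.5}$ colors it needs only $\ceil{n/\sqrt\Delta}\cdot\Delta^{o(1)}$ bits. Our second theorem matches it in the whole range between linear palettes and linear space.

\begin{theorem}\label{lower}
There is a constant $c>0$ such that the following holds for all large $\Delta$, all $2\le C\le2^{c\sqrt{\log\Delta}}$ and all $n\ge n_0(\Delta)$. Suppose that a one-pass randomized W-streaming algorithm properly colors every simple bipartite $n$-vertex graph of maximum degree at most $\Delta$ from a palette of size $C\Delta$, with probability at least $1/2$. Then it uses more than $n\cdot2^{c\,\sigma(\Delta,C)}$ bits, even if its random bits are free.
\end{theorem}

Some points on the curve are listed below.
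\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|}
\hline
\textbf{palette size} & \textbf{bits per vertex}\\\hline
from $C_0\Delta$ to $\Delta\cdot2^{(\log\Delta)^{0.49}}$ & $2^{\Theta(\sqrt{\log\Delta\log\log\Delta})}$\\\hline
$\Delta\cdot2^{\sqrt{\log\Delta}/y}$, for $1/c\le y\le(\log\Delta)^{0.01}$ & $2^{\Theta(\sqrt{\log\Delta\log y})}$\\\hline
$\Delta\cdot2^{\Theta(\sqrt{\log\Delta})}$ & $O(1)$\\\hline
$\Delta^{1.5}$ & at most $\Delta^{-1/2+o(1)}$\\\hline
\end{tabular}
\end{center}

Theorem~\ref{lower} concerns space bounds of the form $n\cdot f(\Delta)$. Its proof lets $n$ tend to infinity with $\Delta$ fixed, so it makes no claim about algorithms that spend $\operatorname{polylog}n$ bits per vertex. We also do not prove a matching lower bound below one bit per vertex.

\subsection{Related work}

The earlier space lower bounds that we know of are $\Omega(n)$ bits, and they need fewer than $2\Delta$ colors. Ghosh and Stoeckl \cite{GS24} proved such a bound for deterministic online algorithms, and Chang et al.\ \cite{CMNS25} for W-streaming algorithms. Without a space restriction, online algorithms need $2\Delta-1$ colors when $\Delta=O(\log n)$ \cite{BMN92}, and $(1+o(1))\Delta$ colors suffice for simple graphs when $\Delta=\omega(\log n)$ \cite{BSVW24}.

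\paragraph*{Ideas from earlier work}
From \cite{CMZ24} we take the division of the stream into intervals, the observation that locally busy vertices are few and can be given more memory, and the treatment of leftover edges as a new stream. Random offsets appear in \cite{CMZ24,SB24}, and a color table with one coordinate for each endpoint in \cite{SB24}. Nested palettes along a hierarchy of time windows, chosen according to the activity of a vertex, are due to \cite{CCZ25}. Trading colors for space by merging vertices is from \cite{GS24}. Our hard instance joins vertices with equal histories, which is also the principle of the lower bound in \cite{BMN92}.

\subsection{Technical Overview}

\paragraph*{The algorithm}
Write the number of the current interval as a vector $t\in\F_2^H$. A vertex that receives edges at a steady rate can use colors indexed by $t$ and forget them afterwards. A vertex $u$ in a burst needs more colors, so it reserves a set of positions $t+D_u$. We put the edge $uv$ at a position
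\[
t+(\text{an element of $D_u$ determined by $v$})+(\text{an element of $D_v$ determined by $u$}).
\]
Each endpoint sees the other's term as a fixed shift, so both may be in a burst at once.

The reservations are made on $L$ levels. Each level handles a block of at least $\ell$ coordinates, where $L\ell\approx\log\Delta$. If every burst is spread over $\operatorname{poly}(R)$ times as many positions as it needs, then a level wastes only about a $1/R$ fraction of the colors. This gives roughly $\Delta e^{O(L/R)}$ colors with $2^\ell R^{O(L)}$ bits per vertex. We also pay for the number of possible sets $D_u$. To keep it small, a vertex lengthens its blocks as it gets busier. The sequence of block lengths is then essentially an integer partition of $H$, and there are only $2^{O(\sqrt H)}$ of these.

\paragraph*{The lower bound}
On each of $L$ time scales, every left vertex is active in a random half of the periods, while the right vertices receive edges steadily. Small memory forces each vertex to take its colors from short lists, and random neighbors must have a color in common. It follows that on a typical scale a color is widely available in only $k=2^{O(\log S/L)}$ periods, where $S$ is the space per vertex. A left vertex is active in a random number of these $k$ periods, so its use of the color fluctuates.

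An algorithm might cancel this fluctuation later, by adapting its choices. We prevent this by also giving the right vertices random patterns, and joining only vertices whose patterns agree so far. Any correction then acts equally on both sides and leaves their difference unchanged. A betting argument adds up these differences over the scales and gives $\log C=\Omega(L/k^2)$. For constant $C$ we need $k\ge L^{\Omega(1)}$, so $\log S=\Omega(L\log L)$. This is the source of the factor $\log\log\Delta$.

\section{Edge coloring with almost linear palette size}

The main step is an algorithm that colors each edge with constant probability.

\begin{proposition}\label{partial}
Let $\Delta$ be a sufficiently large power of $2$, let $2\le R\le\log\Delta$, and put $\ell=\ceil{\sqrt{\log\Delta\log R}}$. There is an online algorithm for multigraphs that uses $n\cdot2^{O(\ell)}$ bits and a palette of size $\Delta\cdot2^{O(\sqrt{\log\Delta/R})}$, always outputs a proper partial coloring, and colors each edge with probability at least $1/5$.
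\end{proposition}

\subsection{Algorithm description}

\paragraph*{Preparation}
For a large integer constant $c_1$, set
\begin{gather*}
L=\ceil{\log\Delta/\ell},\qquad q=2^{c_1\ell},\qquad w=q^2,\qquad H=\log(\Delta/w),\\
\gamma_i=(1+1/R)^{4(L-i)},\qquad q^*=\ceil{8\gamma_0q},\qquad Y=\floor{100L/R}.
\end{gather*}
Then $H\ge1$ and $L\log R=O(\ell)$. Cut the stream into at most $2^H$ \emph{intervals} of $nw$ edges, and number them by the vectors $t\in\F_2^H$ in lexicographic order. A \emph{window of depth $p$} consists of the $2^{H-p}$ intervals with given first $p$ coordinates.

Each vertex draws a random side, left or right, and a random name in $[\Delta^2]$. Edges within a side are left uncolored.

\paragraph*{Tickets}
Parallel edges are colored in bundles. A \emph{ticket of class $j$}, for $0\le j\le H$, has $2^j$ slots and expires at the end of the current window of depth $H-j$. Either it is \emph{void}, or each of its slots has its own color. A vertex files its tickets under the names of its neighbors.

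When an edge $uv$ arrives, compare the tickets that $u$ holds under the name of $v$ with those that $v$ holds under the name of $u$. If their classes or their numbers of used slots differ, leave $uv$ uncolored. Otherwise let $j$ be the least class with no fully used ticket. If there is no ticket of class $j$, open one at both endpoints. Use the next slot of class $j$ at both endpoints, and color $uv$ if the two slots have the same color.

A fully used ticket of class $H$ is dropped at once. Class $H$ has a separate palette of $4w$ groups of $2^H$ colors, and a new ticket takes the first group that is unused at both endpoints. Opening a ticket of class $j<H$ is called a \emph{request} of \emph{weight} $2^j$. The rest of the algorithm answers requests.

Charge a ticket of class $j\ge1$ to the fully used ticket of class $j-1$ under the same name, or to its predecessor of class $H$ if it has one. No ticket is charged twice. So a vertex opens at most $2\Delta/2^H=2w$ tickets of class $H$, and a free group always exists. We also get the following.
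\begin{enumerate}[(R1),leftmargin=*]
\item The requests at $v$ have total weight at most $3\Delta$. In a window of depth at most $H-j$, those of class $j$ weigh at most twice the number of edges that $v$ has received in it so far.
\item The requests of class $j$ at $v$ in one window of depth $H-j$ have distinct other endpoints.
\end{enumerate}
The sequence of requests depends only on the stream, the sides and the names.

\paragraph*{Types}
A \emph{type} is a sequence $\Theta=(j,\delta_1,\delta_2,\dots)$ consisting of a class $j<H$ and finitely many positive integers, called \emph{moves}. It is read as follows. Each side has a state $(p,x)$, initially $(0,0)$. If both sides have $p=H-j$, the type is \emph{complete}. Otherwise it is the turn of the side with the smaller $p$, or of the left side in a tie. For this side put
\[
p'=\min\{H-j,\ p+\ell+x\},\qquad m=\ceil{(p'-p)/\ell}.
\]
Its \emph{block} is the set of coordinates $(p,p']$, and the move $\delta$ changes its state to $(p',x+\delta)$. Each side makes at most $L$ moves. The \emph{floor} of a type is defined by
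\[
f(j)=q/H,\qquad f(\Theta,\delta)=f(\Theta)/(4R^4m\delta^2).
\]

For each type $\Theta$ that ends in a move $\delta$, draw a uniformly random function $\varphi_\Theta$ from $[2^\delta]$ to the vectors supported on the block of that move. Also draw a uniformly random \emph{index} $\iota_v(\Theta)\in[2^\delta]$ for each vertex $v$. All these choices are independent, and are made and stored when first needed.

\paragraph*{Pools}
A \emph{pool} $P$ at a vertex $v$ consists of a type and a window. The type is either complete, in which case $P$ is \emph{final}, or gives the turn to the side of $v$. If $(p,x)$ is the state of that side, then the window has depth $p$. The \emph{level} of $P$ is the number of moves of that side. Let $W(P)$ be the weight of the requests that have entered $P$ so far, and define the \emph{height}
\[
y(P)=f(P)+\frac{W(P)}{2^{x+H-p}\,q},
\]
where $f(P)$ is the floor of the type. A pool is created when first entered, and erased when its window ends.

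A request of class $j$ starts with the type $(j)$ and builds a complete type. On each turn it enters, at the endpoint whose turn it is, the pool $P$ given by its current type and the current window. For $p\le a\le p'$, let $W_a$ be the weight that has entered $P$ during the current window of depth $a$. The next move is the least $\delta\ge1$ such that
\begin{equation}\label{rule}
\frac{W_a}{2^{x+\delta+H-a}\,q}\le\frac{y(P)}{R^3m}\qquad\text{for all }p\le a\le p'.
\end{equation}
When the type is complete, the request enters a final pool at each endpoint. Types, pools and heights depend only on the sequence of requests.

If a request enters $P$ and the next pool it enters at $v$ is $Q$, then $Q$ is a \emph{child} of $P$. The type of $Q$ extends that of $P$ by a move $\delta_Q$ and then by at most $m+1$ moves of the opposite side, since these start at depths in $[p,p']$ that are at least $\ell$ apart. The blocks of the opposite side then cover all coordinates up to $p'$. Let $\base(Q)$ be the restriction to $(p,p']$ of
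\[
t+\sum\nolimits_{\Theta}\varphi_\Theta(\iota_v(\Theta)).
\]
Here $t$ is any interval in the window of $Q$, and $\Theta$ ranges over the prefixes of the type of $Q$ that end in a move of the opposite side.

\paragraph*{Rows and tables}
A pool $P$ of level $i$ owns $\ceil{\gamma_iy(P)}$ \emph{rows}, which it acquires one by one as its height grows. The rows of all pools of level $0$ at $v$ receive consecutive \emph{numbers} modulo $q^*$, starting from a uniformly random offset $r_v$.

A pool $P$ that is not final has a table. Its \emph{cells} are the triples (column, copy, row of $P$), where a column is a vector on the coordinates $(p,p']$ and a copy is an integer in $\{0,\dots,Y\}$. Each new row of a child $Q$ takes $2^{\delta_Q}$ cells of this table. Namely, let $\Theta$ be the type of $P$ followed by $\delta_Q$. For each $\iota\in[2^{\delta_Q}]$ in turn, the row takes a free cell in the column
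\[
\base(Q)+\varphi_\Theta(\iota),
\]
choosing the least copy and then the least row. If no cell in the column is free, it records the copy $Y+1$ and the first row of $P$.

\paragraph*{Answering a request}
At each endpoint $v$ of a request $uv$, choose a uniformly random row of the final pool. Among the cells that this row took in the parent's table, follow the one for $\iota=\iota_u(\Theta)$, the index of the \emph{other} endpoint. This gives a copy and a row of the parent. Repeat until level $0$ is reached. The \emph{label} of $v$ is the sequence of copies, ordered by level and padded with zeros to length $L$. The \emph{number} of $v$ is the number of the last row.

The \emph{position} $g\in\F_2^{H-j}$ is the restriction of $t$ to its first $H-j$ coordinates, plus one vector for each move. This vector is $\varphi_\Theta(\iota_u(\Theta))$ for a move of the side of $v$, and $\varphi_\Theta(\iota_v(\Theta))$ for a move of the side of $u$. Thus, on each block of either endpoint, $g$ equals the column that was followed.

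The \emph{answer} consists of the left and right labels, the left and right numbers, and $g$. The $2^j$ colors of the ticket are obtained by extending $g$ to $\F_2^H$ in all ways. The ticket is void if the entries of either label sum to more than $Y$, or if an earlier non-void ticket in either final pool has the same answer.

\subsection{Proof of correctness}

Fix the sequence of requests.

\begin{lemma}\label{types}
If $c_1$ is large enough, every type that occurs has floor at least $R$. There are $2^{O(\ell)}$ types with this property.
\end{lemma}
\begin{proof}
The left side of \eqref{rule} is at most $2^{a-p-\delta}y(P)$, so every move is $O(\log\Delta)$. Let $\delta_1,\dots,\delta_h$ be the moves of one side, and suppose that $k=h-2\ge1$. For $i<h$, the $i$-th block has length $\ell+\delta_1+\dots+\delta_{i-1}$. Hence $\sum_{i\le k}(k+1-i)\delta_i\le H$. The inequality of arithmetic and geometric means gives
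\[
\prod_{i\le k}\delta_i\le\frac{(H/k)^k}{k!}\le\Big(\frac{eH}{k^2}\Big)^k\le e^{2\sqrt{H/e}} .
\]
So the product of all moves is $2^{O(\ell)}$. The values $m$ of one side sum to at most $2L$, so their product is at most $4^L$. Since $(4R^4)^{2L}=2^{O(\ell)}$, the floor is at least $q/2^{O(\ell)}$, with a constant that does not depend on $c_1$.

The floors of all types of a given length sum to at most $q$. So at most $(2L+1)q$ types have floor at least $1$.
\end{proof}

It follows that a pool of level $i$ owns at most $(1+1/R)\gamma_iy(P)$ rows. The pools of level $0$ at $v$ have total floor at most $q$, so by (R1) they have total height at most $4q$. They therefore own at most $q^*$ rows, and their numbers are distinct.

\begin{lemma}\label{proper}
Suppose that two requests at $v$ have labels with entries at most $Y$, and that their answers yield a common color. Then they have the same final pool at $v$, chose the same row in it, and followed the same indices. Consequently the partial coloring is proper.
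\end{lemma}
\begin{proof}
The number on the side of $v$ identifies a pool of level $0$ and one of its rows. Suppose that we have identified a pool that is not final, and one of its rows. The position gives a column and the label gives a copy. The resulting cell was taken only once, so it identifies a child, a row of that child, and an index. Induction gives the first claim. The two requests then have the same class and the same answer, so at least one of the tickets is void. Finally, each slot at $v$ is used at most once.
\end{proof}

Next we show that the columns of a table are loaded almost evenly.

\begin{lemma}\label{load}
Consider a pool $P$ at a moment when a child acquires a row, and put $y=y(P)$ and $b=p'-p$. Let $A_\delta(z)$ be the total height of the children $Q$, past and present, with $\delta_Q=\delta$ and $\base(Q)=z$. Then
\begin{enumerate}[(a),leftmargin=*]
\item $\sum_Q2^{\delta_Q-b}\,y(Q)\le(1+1/R)\,y$;
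\item $\E\,A_{\delta_Q}(\base(Q))\le6y/R^3$ for every child $Q$.
\end{enumerate}
The expectation is over the functions $\varphi$ of the opposite side's moves by which the children's types extend the type of $P$.
\end{lemma}
\begin{proof}
For a fixed $\delta$ and a fixed window of depth $p'$, no child's type is a prefix of another's. So their floors sum to at most $f(P)/(4R^4m\delta^2)$.

(a) The weights contribute exactly $W(P)/(2^{x+H-p}q)\le y$. To bound the floors, fix $\delta\ge2$. A child with $\delta_Q=\delta$ lies in a window of some depth $a$ for which \eqref{rule} failed with $\delta-1$. In that window $P$ received weight more than $2^{x+\delta-1}qf(P)/(R^3m)$ per interval. The maximal such windows are disjoint, so they cover at most a fraction
\[
\frac{R^3m\,W(P)}{2^{x+\delta-1+H-p}\,qf(P)}\le\frac{2R^3m\,y}{2^\delta f(P)}
\]
of the window of $P$. For $\delta=1$ the last expression is at least $1$. So the floors contribute at most $\sum_\delta y/(2R\delta^2)\le y/R$.

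(b) Fix $\delta=\delta_Q$ and a window of depth $a\in[p,p']$. Apply \eqref{rule} to the last request in this window that made the move $\delta$ in $P$, and add the floors. The children with move $\delta$ in the window have total height at most
\begin{equation}\label{envelope}
2^{p'-a}\cdot\frac{2y}{R^3m}.
\end{equation}
Let $Q'\ne Q$ be a child with move $\delta$. If it has the same type as $Q$, then it has a different window and a different base. Otherwise the two types first differ at a move of the opposite side, which starts at one of at most $m+1$ depths $a$. Up to coordinate $a$ the two shifts of $t$ agree. On $(a,p']$ the shift of $Q'$ is uniform and independent of that of $Q$. So the bases can be equal only if $Q$ and $Q'$ lie in the same window of depth $a$, and then they are equal with probability $2^{a-p'}$. By \eqref{envelope}, each of these depths contributes at most $2y/(R^3m)$, and so does $Q$ itself. The claim follows from $m+2\le3m$.
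\end{proof}

By \eqref{envelope}, no child is higher than its parent. So every pool owns at most $q^*$ rows.

\begin{lemma}\label{copy}
Each entry of a label of a fixed request has expectation at most $12/R$.
\end{lemma}
\begin{proof}
Let the entry $k$ arise in the step from $Q$ to its parent $P$, which has level $i$. Condition on all indices, on the row chosen in the final pool, and on the functions $\varphi_\Theta$ for which $\Theta$ properly extends the type of $Q$. This determines which row of $Q$ is followed. Indeed, the other functions only translate all columns in the table of $Q$, or of one of its descendants, by a common vector. The functions in Lemma~\ref{load}(b) and those of the moves made in $P$ are still uniform. Write $\varphi_\delta$ for the latter.

Use the notation of Lemma~\ref{load} at the moment when this row was acquired. Let $\iota_0$ be the followed index and $z_0=\base(Q)+\varphi_{\delta_Q}(\iota_0)$. At most $(1+1/R)\gamma_{i+1}X$ cells of column $z_0$ are taken, where
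\[
X=\sum_\delta\sum_{\iota\in[2^\delta]}A_\delta(z_0+\varphi_\delta(\iota)).
\]
The copies below $k$ are full in this column, and each has at least $\gamma_iy$ cells. Hence $k(1+3/R)y\le X$.

Write $X=X_0+X_1$, where $X_0=A_{\delta_Q}(\base(Q))$ is the term $(\delta_Q,\iota_0)$. Given the bases and $z_0$, the terms of $X_1$ are independent. Their total mean $\mu$ is at most $(1+1/R)y$ by Lemma~\ref{load}(a). Their total variance is at most
\[
\sum_\delta2^{\delta-b}\sum_zA_\delta(z)^2=\sum_{Q'}2^{\delta_{Q'}-b}\,y(Q')\,A_{\delta_{Q'}}(\base(Q')),
\]
whose expectation is at most $9y^2/R^3$ by both parts of that lemma.

Put $\alpha=RX_0/y$ and $\beta=R|X_1-\mu|/y$. If $k\ge1$, then $\alpha+\beta\ge k(R+3)-(R+1)\ge2k$. So $k\le\alpha+\beta^2$ in all cases, and $\E k\le6/R^2+9/R\le12/R$.
\end{proof}

\begin{lemma}\label{success}
Each edge is colored with probability at least $1/5$.
\end{lemma}
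\begin{proof}
Consider a request $uv$. By Lemma~\ref{copy} and Markov's inequality, each of its labels sums to more than $Y$ with probability at most $0.12$.

Suppose that its final pool at $v$ has state $(H-j,x)$ and has received $N$ requests. Then this pool has at least $N/(2^xq)$ rows. An earlier request $u'v$ in the pool has $u'\ne u$, by (R2). By Lemma~\ref{proper}, it can make our ticket void only if three events occur. The indices of $u$ and $u'$ must agree on all moves of the side of $v$, which has probability $2^{-x}$. The same row must be chosen, which has conditional probability at most $2^xq/N$. The numbers of $u$ and $u'$ must agree, which has conditional probability $1/q^*$ because of the offset $r_u$. Summed over the earlier requests, this is at most $q/q^*\le1/8$.

So the ticket is void with probability at most $0.24+0.25<1/2$, for any sides and names. The endpoints of an edge are on different sides with probability $1/2$. With probability at least $1-2/\Delta$, neither endpoint shares its name with another neighbor of the other endpoint, and then their tickets always agree. The lemma follows.
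\end{proof}

\begin{proof}[Proof of Proposition~\ref{partial}]
It remains to count colors and space. The sum of $R^{-(k_1+\dots+k_L)}$ over all vectors of nonnegative integers is $(1-1/R)^{-L}$. So at most $R^Y(1-1/R)^{-L}$ labels have sum at most $Y$. The palette therefore has size at most
\[
4\Delta+R^{2Y}(1-1/R)^{-2L}(q^*)^2\,2^H=\Delta\cdot2^{O(1+L\log R/R)}=\Delta\cdot2^{O(\sqrt{\log\Delta/R})}.
\]

All data are stored vertex by vertex in self-delimiting form, so no vertex identifiers are needed. By (R1), at most $4nw$ tickets of each class are held at any time. Each ticket and its answer take $O(\log\Delta)$ bits. Apart from the answers, a pool with state $(p,x)$ takes $2^{x+O(\ell)}$ bits: it has at most $2^{\ell+x}$ columns, and each of its rows records at most $2^x$ cells.

Let $I_v$ be the maximum, over depths $a$, of the number of edges that $v$ has received in the current window of depth $a$, divided by $2^{H-a}$. Then $\sum_vI_v\le2(H+1)nw$. In the type of a live pool at $v$, consider the last move $\delta\ge2$ of the side of $v$, if there is one. As \eqref{rule} failed with $\delta-1$, (R1) shows that $2^x\le4R^3mI_v$ just after this move. The later moves add at most $L$ to $x$. So the pool has $2^x\le2^{O(\ell)}(1+I_v)$.

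A vertex has at most one live pool of each type, so by Lemma~\ref{types} all pools take $n\cdot2^{O(\ell)}$ bits. The same estimate shows that every move that occurs has $2^\delta\le n\cdot2^{O(\ell)}$. Hence the functions $\varphi_\Theta$ and the indices also fit in $n\cdot2^{O(\ell)}$ bits.
\end{proof}

\subsection{Coloring leftover edges}

Let $\tau\ge1$ be an integer, and let $\Delta'$ be the least power of $2$ that is at least $\Delta/\tau$. If $\Delta'$ is too small for Proposition~\ref{partial}, the greedy algorithm needs only $O(n\tau)$ bits. Otherwise run $N=c_2\tau$ independent instances of the proposition, for a large constant $c_2$. They have degree bound $\Delta'$, parameter $\min\{R,\log\Delta'\}$ and disjoint palettes. An edge is offered to the instances in order until one colors it. An instance accepts it only if it has accepted fewer than $\Delta'$ edges at each endpoint.

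\begin{lemma}\label{leftover}
A fixed edge is colored by no instance with probability at most $2^{-\tau}$.
\end{lemma}
\begin{proof}
The input of an instance is independent of its own randomness. So the probability that the edge is accepted by $N/3$ instances and stays uncolored is at most $(4/5)^{N/3}$.

If it is accepted less often, then at one endpoint $u$ at least $N/3$ instances accept $\Delta'$ edges each. Given the earlier instances, such an instance colors at least $\Delta'/5$ of these edges in expectation. So it colors at least $\Delta'/10$ of them with probability at least $1/9$. Since $\deg(u)\le\tau\Delta'$, this can happen at most $10\tau$ times. By a Chernoff bound, this case has probability $2^{-\Omega(N)}$.
\end{proof}

Color the remaining edges greedily from $2\Delta-1$ new colors, and store each of their colors at both endpoints. For $\tau=\ceil{2\log\Delta}$ this takes $O(n)$ bits in expectation. If $\tau$ is a large multiple of $\log(n\Delta)$, then with high probability no edge remains. Thus there is a constant $a\ge1$ such that, for all $2\le R\le\log\Delta$, we color the whole multigraph with
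\begin{equation}\label{tradeoff}
\Delta\cdot2^{a\sqrt{\log\Delta/R}}\ \text{ colors}\qquad\text{and}\qquad n\cdot2^{O(\sqrt{\log\Delta\log R})}\ \text{ bits in expectation.}
\end{equation}

\subsection{From linear to sublinear space}

\begin{proof}[Proof of Theorem~\ref{upper}]
Let $C_0=2^{a+1}$. If $C\le2^{2+a\sqrt{\log\Delta}}$, apply \eqref{tradeoff} with $R=\max\{2,a^2\log\Delta/\log^2C\}$. The space is $n\cdot2^{O(\sigma)}$, which is $(n/C)\cdot2^{O(\sigma)}$ in this range.

For larger $C$ we merge vertices as in \cite{GS24}, into groups of size at most $\Gamma=\floor{C/2^{1+a\sqrt{\log\Delta}}}$. Edges inside a group are colored by one counter per group, from $\Gamma\Delta$ colors. The other edges form a multigraph on $\ceil{n/\Gamma}$ vertices with maximum degree at most $\Gamma\Delta\le\Delta^2$. Apply \eqref{tradeoff} to it with $R=2$. This uses at most $C\Delta$ colors in total, and $\ceil{n/C}\cdot2^{O(\sqrt{\log\Delta})}$ bits.
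\end{proof}

\section{A matching lower bound}

The notation of this section is independent of the previous one. An algorithm may write the color of an edge at any time after reading it. We add the position in the stream to its state, which costs $O(\log n)$ bits.

\begin{proposition}\label{main-lb}
Let $Q$ be a sufficiently large integer. Let $L\ge1$, $\Delta$ and $K$ be integers with $2^L\le Q$, $Q^{63L}\le\Delta$ and $\Delta\le K\le Q\Delta$. Suppose that for infinitely many $n$ there is an algorithm as in Theorem~\ref{lower} with palette $[K]$ and at most $Qn$ bits. Then
\[
\ln(64K/\Delta)\ge L\,Q^{-24/L}/14400 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{lower}]
Put $\lambda=\sqrt{\log\Delta}$ and $y=\lambda/\log C$, so that $1/c\le y\le\lambda$. Take
\[
A=\floor{(\log y)/50},\qquad L=\floor{\lambda/(8\sqrt A)},\qquad Q=2^{AL}.
\]
For small $c$ we have $A\ge1$, $Q^{63L}\le\Delta$ and $Q\ge2^{\lambda\sqrt A/16}\ge\max\{C,2^{c\sigma}\}$. With $K=\floor{C\Delta}$, the left side in Proposition~\ref{main-lb} is $O(\lambda/y)$. The right side is $\Omega(\lambda/(y^{0.48}\sqrt{\log y}))$. So the inequality fails if $c$ is small, and $Qn$ bits suffice for only finitely many $n$. For each $\Delta$ there are finitely many triples $(K,L,Q)$, so $n_0$ depends only on $\Delta$.
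\end{proof}

In the rest of the section $Q,L,\Delta,K$ are fixed, and asymptotic notation refers to $n\to\infty$.

\subsection{The input distribution}

\paragraph*{Time}
Put $B=Q^{30}$ and $w=Q^2$. Time is described by an ordered tree of depth $2L$ with leaves $1,\dots,T$, and each leaf consists of $w$ \emph{rounds}. Every internal node other than the root has $B$ children. The root has at least $B$ children, and their number is chosen so that $P=wT$ lies in $[\Delta/8,\Delta/4]$. Nodes at depth $2i$ are \emph{periods of level $i$}, and nodes at odd depth are \emph{phases}. We write $|M|$ for the number of rounds in a node $M$.

\paragraph*{Signs}
There are $N=\floor{n/2}$ vertices on each side. Every vertex $x$ has an independent uniform \emph{sign} $\xi_x(J)\in\{-1,1\}$ for every period $J$ other than the root. Its \emph{history} $h_x(J)$ lists its signs at the earlier siblings of $J$ and at the earlier siblings of the periods above $J$. A left vertex is \emph{active} at a leaf $t$ if it has sign $1$ at all $L$ non-root periods that contain $t$.

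A history at $t$ is \emph{admissible} if it has fewer than $B'=\floor{(1+1/L)B/2}$ positive signs in each phase above $t$. By Hoeffding's inequality, at least half of the histories at $t$ are admissible.

\paragraph*{Edges}
In each round of a leaf $t$, go through the admissible histories $h$, and put $N_h=2^{-|h|}N$. Take the right vertices with history $h$, and take $2^L$ stubs for each active left vertex with history $h$. If either set has size outside $[0.9N_h,1.1N_h]$, do nothing. With probability $1-o(1)$ this never happens. Otherwise draw $\floor{N_h/2}$ edges one after another. Each joins a uniformly random unused stub to a uniformly random unused right vertex.

Right degrees are at most $P$. A left vertex receives edges in at most $T(B'/B)^L\le eT/2^L$ leaves, so its degree is at most $eP\le\Delta$. Each of the $O(n)$ draws repeats an earlier edge with conditional probability $O(1/n)$. So the graph is simple with probability $\Omega(1)$. We may therefore fix the random bits of the algorithm so that the event $\mathcal G$, that it outputs a proper coloring of the input, has probability $\Omega(1)$.

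\subsection{From memory states to lists}

For $0\le b\le T$, \emph{cut $b$} is the moment after leaf $b$. A leaf $t$ \emph{uses} the signs in the histories at $t$, and the signs of left vertices at the periods that contain $t$. A sign is \emph{fresh} at cut $b$ if no leaf $t\le b$ uses it. The \emph{interface} at cut $b$ consists of the signs that are used both before and after it.

Let $\Omega=V\times[K]$. Writing the color $c$ for an edge $uv$ \emph{occupies} the pairs $(u,c)$ and $(v,c)$. Let $X_b$ and $Y_b$ be the sets of pairs occupied before and after cut $b$. Output at the end of the stream counts as part of leaf $T$. Let $\kappa_b$ consist of the interface and the memory state at cut $b$. Given $\kappa_b$, the past and the future of the run are independent.

For $0<b<T$ put $r_b=\ceil{\log n}^b$. For each possible value of $\kappa_b$, draw in advance $r_b$ independent \emph{samples} of $X_b$ conditioned on that value. In the actual run, let $F_b$ be the union of those samples for the actual $\kappa_b$ that are disjoint from $Y_b$. Put $F_0=\emptyset$ and $F_T=\Omega$. Once the samples are fixed, $F_b$ is one of $2^{o(n)}$ sets determined by $\kappa_b$. It is also one of $2^{Qn+o(n)}$ sets determined by the interface.

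\begin{lemma}\label{separate}
With probability $1-o(1)$, the event $\mathcal G$ implies the following. For all $b<b'$ we have $|X_b\setminus F_b|=o(n)$ and $|F_b\setminus F_{b'}|=o(n)$. All but $o(n)$ edges are colored during the leaf in which they arrive.
\end{lemma}
\begin{proof}
Only the cuts strictly between $0$ and $T$ need an argument. Given $\kappa_b$ and $Y_b$, the set $X_b$ and the $r_b$ samples are exchangeable. Fix a pair in $\Omega$. The probability that $X_b$ is the only one of these sets that contains the pair and avoids $Y_b$ is at most $1/(r_b+1)$. Hence
\begin{equation}\label{cover}
\E\big[\mathbf 1_{X_b\cap Y_b=\emptyset}\,|X_b\setminus F_b|\big]\le|\Omega|/r_b .
\end{equation}

Now replace the past of cut $b$ by the past that produced one of the samples. The hybrid run has the same distribution as the actual run, and is independent of the samples for cut $b'$. It has the same $\kappa_{b'}$ and $Y_{b'}$, and so the same $F_{b'}$. If $\mathcal G$ holds and the sample avoids $Y_b$, then in the hybrid run $X_{b'}$ contains the sample and avoids $Y_{b'}$. Apply \eqref{cover} at $b'$ to each of the $r_b$ hybrids. This gives $\E[\mathbf 1_{\mathcal G}|F_b\setminus F_{b'}|]\le r_b|\Omega|/r_{b'}=o(n)$. Markov's inequality yields the first two claims.

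For the last claim, fix the signs and the edges after cut $b$. Each memory state determines the remaining output, and so a multiset of edges that are colored after the cut but did not arrive after it. On $\mathcal G$ they all arrived before it. Any $k$ given edges do so with probability at most $(O(1)/n)^k$, since each of the $O(n)$ draws produces a given edge with conditional probability $O(1/n^2)$. A union bound over the $2^{O(n)}$ states gives $k=O(n/\log n)$.
\end{proof}

For a node $M$ that lasts from cut $b$ to cut $b'$, define the \emph{list} of $x$ by
\[
\Lambda_x(M)=\{c:(x,c)\in F_{b'}\setminus F_b\}.
\]
Let $U_x(t)$ be the set of colors written at $x$ during leaf $t$. The \emph{record} of $x$ consists of its signs, its lists and its sets $U_x(t)$. The number of possible records does not depend on $n$. The signs at periods strictly below a node $M$ are \emph{inner} for $M$, and the others are \emph{outer}.

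\begin{lemma}\label{limit}
There are a random left record $v$ and a random right record $u$ with the following properties, where $x$ denotes either of them.
\begin{enumerate}[(P1),leftmargin=*]
\item The list of the root is $[K]$. The list of each internal node is partitioned by the lists of its children, and $U_x(t)\subseteq\Lambda_x(t)$.
\item The signs of $x$ that are fresh at cut $b$ are uniform. They are jointly independent of its other signs and of all $\Lambda_x(t)$ and $U_x(t)$ with $t\le b$.
\item For every node $M$, the mutual information between $\Lambda_x(M)$ and the inner signs of $x$, given its outer signs, is at most $5Q$ bits.
\item The quantity $\Pr[h_x(t)=h,\ c\in U_x(t)]$ is the same for $u$ and $v$. It equals $D\nu(t,h,c)$ for a number $D\ge P/4$ and a distribution $\nu$. Under $\nu$, the pair $(t,h)$ has probability at most $2\cdot2^{-|h|}/T$. Also, $U_v(t)$ is empty unless $v$ is active at $t$.
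\item For a period $J$, put $\rho(J,h,c)=\Pr[c\in\Lambda_u(J)\mid h_u(J)=h]$. Under $\nu$, we have $\rho(t,h,c)\ge Q^{-6}$ with probability at least $0.95$.
\end{enumerate}
\end{lemma}
\begin{proof}
We describe events of probability $1-o(1)$. For each large $n$ we choose a run in which they hold together with $\mathcal G$. Along a subsequence, the empirical distributions of the records on the two sides converge, and $v$ and $u$ are drawn from the limits.

Property (P1) follows from Lemma~\ref{separate} and $F_b\cap Y_b=\emptyset$. For (P4), both probabilities count the edges of color $c$ drawn in leaf $t$ for history $h$, divided by $N$. Their sum over $c$ is $2^{-|h|}w/2$ if $h$ is admissible, and $0$ otherwise. For the remaining properties, fix the samples.

(P2) Fix the signs used before cut $b$ and the edges before it. There are $2^{o(n)}$ candidates for $(F_0,\dots,F_b)$, and the fresh signs are still independent and uniform. Apply Hoeffding's inequality to each empirical frequency, and take a union bound over the candidates.

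(P3) The interfaces at the two ends of $M$ contain only outer signs. So once the outer signs of all vertices are fixed, there are $2^{4QN+o(n)}$ candidates for the family of lists $\Lambda_x(M)$. Fix one of them. By the method of types, the empirical conditional mutual information on a given side exceeds $5Q$ with probability at most $2^{-5QN+o(n)}$. Take a union bound.

(P5) Fix all signs and one of the $2^{4QN+o(n)}$ candidates for the lists at a leaf $t$. Call a color \emph{rare} for $h$ if it is in the lists of less than a $2Q^{-6}$ fraction of the right vertices with history $h$. Call an edge \emph{lucky} if the list of its left endpoint has at most $Q^5$ colors and the two lists share a rare color. Given the earlier draws, an edge is lucky with probability at most $Q^5\cdot2Q^{-6}\cdot1.1/0.4\le6/Q$. So the leaf has more than $wN/100$ lucky edges with probability at most $2^{wN}(6/Q)^{wN/100}\le2^{-Q^2N}$. By a union bound, there are at most $PN/100$ lucky edges in all.

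By (P1), $|\Lambda_v(t)|>Q^5$ holds for at most $K/Q^5$ leaves. In these leaves $v$ has at most $2^LwK/Q^5\le8P/Q$ edges. So the probability under $\nu$ that $\rho(t,h,c)<Q^{-6}$ is at most $(P/100+8P/Q)/D\le0.05$.
\end{proof}

From now on we work only with these two random records.

\subsection{Betting on the signs}

Put $k=\ceil{4Q^{12/L}}$. Let $J'$ be a period with grandparent $J$, let $h'$ be a history at $J'$, and let $h$ be its restriction to $J$. Call $J'$ \emph{hot} for $(h',c)$ if
\[
\rho(J',h',c)\ge\max\Big\{\frac{Q^{-6}}2,\ \frac{\rho(J,h,c)}k\Big\}
\qquad\text{and}\qquad
\sum_{c'}\rho(J',h',c')\le Q^3|J'| .
\]
Call it \emph{marked} for $(h',c)$ if it is hot and has fewer than $2k$ hot earlier siblings. This makes sense because $h'$ determines the histories at the earlier siblings.

\begin{lemma}\label{marks}
Draw $(t,h,c)$ from $\nu$, and let $J_0,\dots,J_L=t$ be the periods that contain $t$. In expectation, at least $L/3$ of $J_1,\dots,J_L$ are marked.
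\end{lemma}
\begin{proof}
Let $h_i$ be the restriction of $h$ to $J_i$, and put $\rho_i=\rho(J_i,h_i,c)$. Let $\epsilon_i$ be the total variation distance between the law of $\Lambda_u(J_{i-1})$ given $h_u(J_i)=h_i$ and its law given $h_u(J_{i-1})=h_{i-1}$.

First let $t$ and $h$ be uniform. A period that is not a leaf has at least $B$ phases, and their signs are independent. By (P3), the signs within an average phase carry at most $5Q/B$ bits of information about the list of the period, given its history. Pinsker's inequality gives $\E\epsilon_i\le\sqrt{5Q/B}\le Q^{-14}$. By (P1), the mean of $\sum_{c'}\rho(J_i,h_i,c')/|J_i|$ is $K/P\le8Q$. Now apply Markov's inequality, (P4) and (P5). With probability at least $0.9$ under $\nu$, we have $\rho_L\ge Q^{-6}$, and for every $i$ both $\epsilon_i\le Q^{-8}$ and the second condition for being hot hold. Assume this.

Let $J''$ be $J_i$ or one of its earlier siblings, with history $h''$ given by $h_i$. The signs of $u$ at $J''$ and at its later siblings are fresh at the end of $J''$. So (P2) gives $\rho(J'',h'',c)=\Pr[c\in\Lambda_u(J'')\mid h_u(J_i)=h_i]$. These lists are disjoint subsets of $\Lambda_u(J_{i-1})$, and hence
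\[
\sum_{J''}\rho(J'',h'',c)\le\rho_{i-1}+Q^{-8}.
\]
In particular $\rho_i\le\rho_{i-1}+Q^{-8}$, so all $\rho_i$ are at least $Q^{-6}/2$. The displayed sum is then at most $2\rho_{i-1}$. Thus at most $2k$ of these periods are hot, and $J_i$ is marked whenever $\rho_i/\rho_{i-1}\ge1/k$.

The $L$ ratios $\rho_i/\rho_{i-1}$ are at most $2$, and their product is at least $Q^{-6}\ge2^Lk^{-L/2}$. So at least $L/2$ of them are at least $1/k$.
\end{proof}

For a phase $I$, let $G_x(I,c)$ be the sum of $\xi_x(J)$ over the children $J$ of $I$ that are marked for $(h_x(J),c)$. Then $|G_x(I,c)|\le2k$. By (P1), each color $c$ lies in the list of $x$ at exactly one leaf. Let $I_1,\dots,I_L$ be the phases above this leaf, from the top down. Put $\theta=1/(48k^2)$ and define
\[
Z_i(v,c)=\prod_{j\le i}\big(1+\theta G_v(I_j,c)\big),\qquad
Z_i(u,c)=\prod_{j\le i}\big(1-\theta G_u(I_j,c)\big).
\]
The left side bets that marked signs are positive, and the right side bets that they are negative. Every factor lies in $[1/2,3/2]$. We show that the bets are almost fair when averaged over all colors, but gain on the colors that are used.

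\begin{lemma}\label{fair}
$\E\sum_{c\in[K]}Z_L(x,c)\le2K$ for $x\in\{u,v\}$.
\end{lemma}
\begin{proof}
The difference $\sum_c(Z_i-Z_{i-1})(x,c)$ equals $\pm\theta\sum_I\sum_J\xi_x(J)N_J$. Here $I$ ranges over the phases at depth $2i-1$, $J$ ranges over the children of $I$, and
\[
N_J=\sum_{c\in\Lambda_x(I)}Z_{i-1}(x,c)\cdot\mathbf 1[J\text{ is marked for }(h_x(J),c)].
\]
This quantity is determined by $\Lambda_x(I)$, the outer signs for $I$, and the signs at the earlier siblings of $J$. Let $\mathcal F_J$ denote this information. The period $J$ is hot for at most $2Q^9|J|$ colors, and $Z_{i-1}\le2^L\le Q$. So $0\le N_J\le2Q^{10}|I|/B$.

By (P3) and the chain rule, $\sum_J\big(1-\mathrm H(\xi_x(J)\mid\mathcal F_J)\big)\le5Q$, where $\mathrm H$ is entropy. The inequalities of Pinsker and Cauchy--Schwarz give
\[
\sum_J\E\big|\E[\xi_x(J)\mid\mathcal F_J]\big|\le\sqrt{10QB}.
\]
So each of the $L$ steps changes the expectation by at most $2Q^{10}P\sqrt{10Q/B}\le K/L$. The initial value is $K$.
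\end{proof}

\begin{proof}[Proof of Proposition~\ref{main-lb}]
For $x\in\{u,v\}$, draw a record together with a leaf $t$ and a color $c$, weighting the law of $x$ by $\mathbf 1[c\in U_x(t)]/D$. Write $\E_x$ for expectation in this experiment. By (P4), $(t,h_x(t),c)$ has distribution $\nu$ on both sides. By (P1), the sets $U_x(t)$ are disjoint, and the phases $I_i$ in $Z_L(x,c)$ are those above $t$. Jensen's inequality, Lemma~\ref{fair} and $D\ge\Delta/32$ give
\begin{equation}\label{jensen}
\E_x\ln Z_L(x,c)\le\ln(2K/D)\le\ln(64K/\Delta).
\end{equation}

Let $J_i$ be the child of $I_i$ that contains $t$. We compare $\E_vG_v(I_i,c)$ with $\E_uG_u(I_i,c)$.
\begin{itemize}[leftmargin=*]
\item The contribution of the earlier siblings of $J_i$ is a function of $(t,h_x(t),c)$. So it has the same mean on both sides.
\item The sign at a later sibling is fresh at cut $t$, and whether that sibling is marked depends only on $c$ and its history. By (P2) it contributes $0$ in expectation.
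\item At $J_i$ itself, the left sign is $1$ because $v$ is active. The right sign is fresh at cut $t$, so it contributes $0$ in expectation.
\end{itemize}
Hence $\E_vG_v(I_i,c)-\E_uG_u(I_i,c)=\Pr_\nu[J_i\text{ is marked}]$. We have $\ln(1+z)\ge z-z^2$ for $|z|\le1/2$. Adding \eqref{jensen} for the two sides and using Lemma~\ref{marks}, we obtain
\[
2\ln(64K/\Delta)\ge\frac{\theta L}3-8k^2\theta^2L=\frac L{288k^2}.
\]
Since $k\le5Q^{12/L}$, the proposition follows.
\end{proof}

\end{document}
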